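# The Bolza surface maximizes the determinant of the Laplacian in genus two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that among all smooth metrics of fixed area on a closed orientable surface of genus two, the determinant of the Laplacian has a unique maximizer: the Bolza surface with its constant curvature metric. We also prove that the Petersson norm of Igusa's cusp form is maximal exactly at the Bolza curve. The proof reduces both statements to inequalities for six points on the sphere.

## 1. Introduction

Let $\det\Delta$ be the zeta-regularized determinant of the Laplacian, with the zero eigenvalue omitted. Osgood, Phillips and Sarnak [OPS] proved that on a surface of positive genus, with conformal class and area fixed, the constant curvature metric is the unique maximizer of $\det\Delta$. The problem of finding the best conformal class goes back to that paper and to Sarnak [S2]. In genus one the answer is the hexagonal torus [OPS]. In higher genus a maximizer exists, because the determinant tends to zero under degeneration [W], but to our knowledge it has not been identified in any genus $g\ge2$.

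In genus two the expected answer is the Bolza surface $B$, that is, the curve $y^2=\zeta^5-\zeta$ with its hyperbolic metric. The following was known.

- Strohmaier and Uski [SU] computed $\det\Delta_B=4.72273\ldots$, and Kalvin [K1] found a closed formula for this number.
- By symmetry $B$ is a critical point [KKK, St, K1]. Numerical experiments indicate that it is a local maximum [St]. Local extremality of some related thermal functionals has a computer-assisted proof [dO].
- For the Bergman metric, Klein, Kokotov and Korotkin [KKK] found numerically that the Bolza curve is the global maximum.
- For flat conical metrics on bielliptic curves, Kalvin [K2] evaluated the determinant explicitly. As he notes, the hyperbolic case is obstructed by the absence of an explicit uniformization.

**Theorem 1.** Every smooth Riemannian metric of area $4\pi$ on a closed orientable surface of genus two satisfies
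$$\det\Delta\le\det\Delta_B,$$
with equality only if it is isometric to $B$.

By [S1], it follows that $B$ is the unique maximizer in genus two of $Z'(1)$, where $Z$ is the Selberg zeta function.

For $\Omega$ in the Siegel half-space of degree two, put $\|\theta_\delta\|=(\det\operatorname{Im}\Omega)^{1/4}|\theta_\delta(0,\Omega)|$ and $\mathcal F=\prod_{\delta\text{ even}}\|\theta_\delta\|$. Up to a constant, $\mathcal F^2$ is the Petersson norm of Igusa's form $\chi_{10}$. Our second theorem proves the numerical finding of [KKK].

**Theorem 2.** The function $\mathcal F$ attains its maximum, $0.3106\ldots$, exactly at the period matrices of the Bolza curve.

**Method.** Up to a constant, we write $-3\log\det\Delta$ as a sum $\mathcal A+L$ of two functions of the branch points. The first is expressed by an arithmetic-geometric mean, and the second is a Liouville action. Both obey variational principles in the same direction, so test measures give lower bounds for both. The uniformization is then needed only at $B$.

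We borrow several ideas: Borchardt's mean [B], Hermite interpolation bounds for point energies [KY, CK], smearing of charges [LN], and differentiation of the Liouville action in the cone angle [ZZ] (see also [AB, K1]). No computer search is involved. The decimals in the proof are values of explicit expressions, and those in inequalities are rounded in the safe direction.

**Notation.** We write $\operatorname{Ent}(w)=-\sum w\log w$, and $\mathrm{KL}$ for relative entropy. Put
$$h(z)=(1+z)\log(1+z)-z .$$
By the integral form of Taylor's remainder, both $h(z)/z^2$ and $(h(z)-z^2/2+z^3/6)/z^4$ decrease on $[-1,\infty)$. *Gibbs' inequality* is $\log\sum b\ge\sum w\log b+\operatorname{Ent}(w)$ for a probability vector $w$.

## 2. Reduction to six points

Let $X$ be the curve $y^2=f(\zeta)=\prod_{j=1}^6(\zeta-\zeta_j)$. Let $p_j\in S^2\subset\mathbb R^3$ be the stereographic image of $\zeta_j$. Put
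$$t_{ij}=p_i\cdot p_j,\qquad M_{ij}=1-t_{ij},\qquad E=\tfrac12\sum_{i<j}\log M_{ij}.$$
We call the 15 pairs $ij$ *edges*.

**The theta term.** Let $T$ run over the ten partitions of $\{1,\dots,6\}$ into two triples. Write $ij\subset T$ if $i,j$ lie in the same triple, and put
$$x_T=\prod_{ij\subset T}M_{ij}^{1/4}.$$
Even subsets modulo complement form a group $\mathbb G\cong(\mathbb Z/2)^4$, whose nonzero elements are the edges. Odd subsets modulo complement form a $\mathbb G$-torsor, which is the set of theta characteristics. The partitions $T$ are the even characteristics. Extend $x$ by zero to the other six.

For a nonnegative function $b$ on $\mathbb G$ or on this torsor, define
$$b'_v=\Big(\frac1{16}\sum_u b_ub_{u+v}\Big)^{1/2}\quad(v\in\mathbb G),\qquad \mathcal M(b)=\lim_{n\to\infty}\sum_v b^{(n)}_v ,$$
where $b^{(n)}$ is the $n$-th iterate of $b\mapsto b'$. The sums decrease with $n$, by Cauchy–Schwarz. Set
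$$\mathcal A(p)=6\log\mathcal M(x)-E .$$

**The Liouville term.** Let $\sigma$ be the round probability measure on $S^2$. Put
$$g(x,y)=-\tfrac12\log\tfrac{1-x\cdot y}2-\tfrac12,\qquad U_p=\sum_j g(\cdot,p_j).$$
The kernel $g$ has mean zero and is positive semidefinite. For a probability measure $\mu$ define
$$F_p(\mu)=\mathrm{KL}(\mu|\sigma)-\int U_p\,d\mu+\iint g\,d\mu\,d\mu,\qquad L(p)=-\inf_\mu F_p(\mu).$$
Let $\mu_p$ be the normalized pushforward of the hyperbolic area of $X$. Liouville's equation is the Euler–Lagrange equation of $F_p$, so
$$F_p(\mu)-F_p(\mu_p)=\mathrm{KL}(\mu|\mu_p)+\iint g\,d(\mu-\mu_p)\,d(\mu-\mu_p)\ge0 .$$
Thus $L=-F_p(\mu_p)$.

In the plane, write $V_\mu(\zeta)=\int\log|\zeta-\zeta'|\,d\mu(\zeta')$, and let $dA$ be Lebesgue measure. Then
$$F^\flat_p(\mu):=\int\Big(\log\frac{d\mu}{dA}+\log|f|-V_\mu\Big)d\mu=F_p(\mu)+\frac12\sum_j\log(1+|\zeta_j|^2)+\text{const}.\tag{2.1}$$

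**Proposition 3.** For the hyperbolic metric on $X$,
$$3\log\det\Delta=\text{const}-\mathcal A(p)-L(p),$$
with a universal constant. Moreover $\mathcal F=(8/\mathcal M(x))^5e^{E}$.

*Proof.* We use three known formulas.

(a) For the Bergman metric, $\det\Delta=\text{const}\cdot\mathcal F^{1/3}$ [Y; KKK, §1].

(b) Polyakov's formula [OPS]: passing from $m_0$ to $m_1=e^{2\psi}m_0$ changes $\log(\det\Delta/\text{Area})$ by $-\frac1{12\pi}\int\psi\,(K_0dA_0+K_1dA_1)$.

(c) Thomae's formula [M], combined with the bilinear relations:
$$\|\theta_T\|^4=\text{const}\cdot\det N\prod_{ij\subset T}|\zeta_i-\zeta_j|,\qquad N=\Big(\int_{\mathbb C}\frac{\zeta^k\bar\zeta^l}{|f|}\,dA\Big)_{k,l=0,1}.$$

Both the hyperbolic and the Bergman metric have the form $e^{2V_\mu+c}|d\zeta|^2/|f|$ with $\mu$ a probability measure. Their curvature forms push forward to $-4\pi\mu$. By (b), the difference of their values of $3\log\det\Delta$ is, up to a constant, the difference of their values of $c+\int V_\mu d\mu$.

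For the hyperbolic metric this quantity is $F_p^\flat(\mu_p)+\log2\pi$. For the Bergman metric, $e^{2V_\mu+c}=e^c(|\zeta-\zeta_0|^2+r^2)$ is a Hermitian form of determinant $\text{const}/\det N$. The quantity is then $c+\log r+\frac12=-\frac12\log\det N+\text{const}$. By (c), $\mathcal F=\text{const}\cdot(\det N)^{5/2}\prod_{i<j}|\zeta_i-\zeta_j|$. Hence
$$3\log\det\Delta=\text{const}+\sum_{i<j}\log|\zeta_i-\zeta_j|+3\log\det N+F_p^\flat(\mu_p).\tag{2.2}$$

For $n=(l,m)\in\mathbb Z^2\times\mathbb Z^2$, let $|n|^2$ be the squared norm of $l+\Omega m$ for the form $(\operatorname{Im}\Omega)^{-1}$. Poisson summation gives, for all $\delta\in(\mathbb Z/2)^4$,
$$2\|\theta_\delta\|^2=\sum_n(-1)^{l\cdot m+\delta\cdot n}e^{-\pi|n|^2/2}.$$
Put $b_v(s)=\sum_n(-1)^{v\cdot n}e^{-\pi s|n|^2}$, which is positive by Poisson summation. Orthogonality of characters and the parallelogram law give $(2\|\theta\|^2)'=b(1)$ and $b(s)'=b(2s)$. Since $b_v(s)\to1$ as $s\to\infty$, we get $\mathcal M(\|\theta\|^2)=8$.

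By (c) and homogeneity, $\|\theta_T\|^2=8x_T/\mathcal M(x)$ and
$$\det N=\text{const}\cdot\mathcal M(x)^{-2}\prod_j(1+|\zeta_j|^2)^{-1}.$$
The first identity gives the formula for $\mathcal F$. Insert the second identity and (2.1) into (2.2). The terms $\log(1+|\zeta_j|^2)$ cancel, since $\frac52-3+\frac12=0$. ∎

## 3. Balanced configurations

By the standard conformal barycenter argument, a Möbius transformation makes $\sum p_j=0$. **We assume this from now on.** Then $\sum_{j\ne i}t_{ij}=-1$ for each $i$.

The Bolza curve corresponds to the regular octahedron, where twelve of the $t_{ij}$ are $0$ and three are $-1$. We denote the values there by $E_0,\mathcal A_0,L_0,M^0,x^0$, and put $\mathcal E=E_0-E$. Define
$$S_2=\sum_{i<j}t_{ij}^2-3,\qquad S_3=\sum_{i<j}t_{ij}^3+3,\qquad Q=\sum_{i<j}t_{ij}^2(1+t_{ij})^2 .$$
Let $e_1,e_2,e_3$ be the eigenvalues of the traceless matrix $\sum p_jp_j^{\mathsf T}-2I$. Then $2S_2=\sum e_k^2$ and $2S_3=|\sum p_j^{\otimes3}|^2$. Consequently
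$$0\le S_2\le12,\quad S_3\ge0,\quad e_k\le\sqrt{4S_2/3},\quad J:=\sum e_k^3\le\tfrac2{\sqrt3}S_2^{3/2}.\tag{3.1}$$
For a polynomial $P=\sum_{k\le4}P_kt^k$ we have
$$\sum_{i<j}P(t_{ij})=12P(0)+3P(-1)+(P_2-P_4)S_2+(P_3-2P_4)S_3+P_4Q.\tag{3.2}$$

The function $\gamma(t)=-\frac12\log(1-t)$ has positive fourth derivative. It therefore dominates its Hermite interpolant with double nodes $0$ and $-1$, which is
$$H(t)=\tfrac t2+\beta_2t^2+\beta_3t^3,\qquad\beta_2=\tfrac54-\tfrac32\log2,\quad\beta_3=\tfrac34-\log2 .$$
The same argument applies to $(1-t)\log(1-t)$, whose fourth derivative is at least $1/4$. We obtain
$$\mathcal E\ge\mathcal H:=\beta_2S_2+\beta_3S_3\ge0,\tag{3.3}$$
$$\sum_{i<j}M_{ij}\log M_{ij}\ge6\log2+(5\log2-3)S_2+(3\log2-2)S_3+Q/96.\tag{3.4}$$

For a function $m$ on edges put $(\mathcal Im)_T=\sum_{ij\subset T}m_{ij}$. An edge lies in four partitions, two adjacent edges lie in one, and two disjoint edges lie in two. Hence
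$$\sum_{T\supset ij}(\mathcal Im)_T=4m_{ij}\qquad\text{whenever }\sum_{j\ne i}m_{ij}=0\text{ for all }i.\tag{3.5}$$
So $\mathcal I/2$ is an isometry from such functions onto the zero-sum vectors in $\mathbb R^{10}$.

Let $s_T$ be the squared length of the sum of the points in either triple of $T$, and put $y_T=s_T-\frac95$. Then $y=-\mathcal I(M-\frac65)$. Also $s_T\le\frac32(2+\max e_k)\le3+\sqrt{3S_2}$.

**Lemma 4.** We have $\sum y_T=0$ and
$$\sum y_T^2=9.6+4S_2,\qquad\sum y_T^3=3.84+14.4S_2+4J-8S_3,$$
$$\sum y_T^4\le10.752+42.56S_2+10S_2^2+19.2J+9.6S_3-8Q .$$

*Proof.* Let $Y=\sum_{i<j}\epsilon_i\epsilon_jt_{ij}$ with independent uniform signs $\epsilon_i$. On the 32 patterns modulo global sign, $Y$ takes the values $-3$ (once), $-1$ (six times), $1+4t_{ij}$ and $2s_T-3$.

Let $A=(t_{ij})$ with zero diagonal. Its eigenvalues are $1+e_k$ and $-1,-1,-1$. With $d_i=\sum_{j\ne i}t_{ij}^2$, expansion gives
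$$\mathbb EY^2=3+S_2,\qquad \mathbb EY^3=\operatorname{tr}A^3=6S_2+J,$$
$$\mathbb EY^4=3(3+S_2)^2+4\sum_{i<j}t_{ij}^4+3\operatorname{tr}A^4-6\sum d_i^2.$$
Here $\operatorname{tr}A^4=6+12S_2+4J+2S_2^2$ and $\sum d_i^2\ge\frac23(3+S_2)^2$. Subtract the contributions of the first 22 patterns using (3.2). ∎

At the octahedron, $x^0_T=1$ for the four partitions into opposite faces, and $x_T^0=\sqrt2$ for the other six. So $(x^0)'_v$ equals $1$ at $v=0$, equals $1/\sqrt2$ on the three antipodal edges, and equals $\frac12\sqrt{1+\sqrt2}$ on the other twelve. Therefore
$$\mathcal A_0\le6\log\Big(1+\tfrac3{\sqrt2}+6\sqrt{1+\sqrt2}\Big)-\tfrac32\log2<14.0877.\tag{3.6}$$

## 4. The Liouville term

### 4.1. The value at the octahedron

**Lemma 5.** $L_0\le0.12061$.

*Proof.* Let $p$ be the octahedron. For $s\in(\frac23,1]$ put
$$F(s)=\inf_\mu\Big[\mathrm{KL}(\mu|\sigma)-s\int U_p\,d\mu+(3s-2)\iint g\,d\mu\,d\mu\Big].$$
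This function is concave and bounded. As in §2, the minimizer $\mu$ is the normalized area of the hyperbolic metric with cone angles $2\pi\vartheta$, where $\vartheta=1-s/2$. It satisfies
$$\log\frac{d\mu}{d\sigma}=sU_p-2(3s-2)\int g(\cdot,y)\,d\mu(y)+C_s .$$
Let $\ell(s)$ be the value of $\log(d\mu/d\sigma)-sU_p$ at a vertex. With $G=\iint g\,d\mu\,d\mu$, we have
$$F=C_s-(3s-2)G,\qquad F'=3G-\int U_p\,d\mu,\qquad\ell=C_s-\tfrac{3s-2}3\int U_p\,d\mu,$$
the second identity holding almost everywhere. So $((3s-2)F)'=3\ell$, and $L_0$ is the average of $-\ell$ over $[\frac23,1]$.

Choose the coordinate $z$ in which the vertices are $0,\infty,\pm1,\pm i$, and put $b=\vartheta/4$. The developing map to the unit disc is the Schwarz triangle function
$$\omega=Cz^{\vartheta}\,\frac{{}_2F_1(\frac12-2b,\frac12-b;1+b;z^4)}{{}_2F_1(\frac12-3b,\frac12-2b;1-b;z^4)}.\tag{4.1}$$
The faces are equilateral with angles $\pi\vartheta/2$, so $|\omega(1)|^2=2\cos\frac{\pi\vartheta}2-1$. Gauss's summation formula gives
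$$C^2=\Big(2\cos\frac{\pi\vartheta}2-1\Big)\bigg(\frac{\Gamma(1-b)\Gamma(\frac12+3b)}{\Gamma(1+b)\Gamma(\frac12+b)}\bigg)^2,\qquad\ell=\log\frac{2\vartheta^2C^2}{4-6\vartheta}+s(3-\log4).$$

The fourth derivative of $-\ell$ in $\vartheta\in[\frac12,\frac23]$ is positive. Indeed, $-2\log\vartheta$ contributes at least $60$, and the Gamma factors contribute at least $-8$. The remaining factor $(2\cos\frac{\pi\vartheta}2-1)/(4-6\vartheta)$ is entire of order one with real zeros, so it contributes a positive amount.

Simpson's rule therefore overestimates the average. At $\vartheta=\frac12,\frac7{12},\frac23$, the values of $-\ell$ are $0.218993$, $0.114457$, $0.046811$ to six places. Simpson's rule gives $0.120606$. ∎

### 4.2. A global bound

**Lemma 6.** $L(p)\ge0.12021+0.095\,\mathcal H$.

*Proof.* Parametrize the cap $t\ge0.8$ about a pole by $a=(1-t)/2=y^2/10$, with $0\le y\le1$. Let $K=10(1/y-1)$ on this cap and $K=0$ elsewhere. Then $K\sigma$ is a probability measure, under which $y$ has density $2(1-y)$. We test $F_p$ with
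$$\frac{d\mu}{d\sigma}(x)=0.7+\frac1{20}\sum_jK(x\cdot p_j).$$

The mean of $g(\cdot,x)$ over the circle at level $a$, for $x$ at level $a'$, is
$$-\tfrac12\big[\log\max(a,a')+\log(1-\min(a,a'))+1\big].$$
Write $*$ for spherical convolution, and put $k_0=-\frac12\mathbb E\log(1-a)=0.0085062\ldots$. The formula shows that $K*\gamma=\gamma+k_0$ for $t\le0.8$, and that $K*\gamma\le\frac12\log5+\frac32+k_0$ everywhere.

At the octahedron the caps are disjoint. Put $G=2\log2-\frac52$. For independent $a,a'$ put $k_1=-\frac12\mathbb E\log(1-\min(a,a'))\approx0.003370$. Then
$$\begin{aligned}
\textstyle\int U_p\,d\mu&=0.3\,(\tfrac12\log10+1+G+5k_0)=0.324035\ldots,\\
\mathrm{KL}(\mu|\sigma)&=\log0.7+0.3+0.75\log1.4=0.195679\ldots,\\
\textstyle\iint g\,d\mu\,d\mu&=0.015\,(\tfrac12\log10+\tfrac5{12}+k_1+G+10k_0)=0.008140\ldots.
\end{aligned}$$
So $-F_p(\mu)\ge0.12021$ there.

For general $p$, put $\chi=\log(1+K/14)$. Then $\log(d\mu/d\sigma)\le\log0.7+\sum_j\chi(x\cdot p_j)$. This gives
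$$-F_p(\mu)\ge\text{const}+\frac1{10}\sum_{i<j}(K*\psi)(t_{ij}),\qquad\psi=\gamma-\chi-\frac{K*\gamma-k_0}{20},$$
with equality at the octahedron. By (3.2), it suffices to prove $K*\psi\ge0.95(H+k_0)$, with equality at $0$ and $-1$.

For $t\le0.8$ we have $\psi=0.95\gamma$. For $t\le0.28$ the two caps are disjoint, so $K*\psi=0.95(\gamma+k_0)$, and the claim follows.

To treat $t\ge0.28$, let $P=t/2+t^2/4+t^3/6\le\gamma$. On the cap,
$$\gamma-\chi=\tfrac12\log5-\log\tfrac{5+2y}7\ge\tfrac12\log5+\tfrac27(1-y),\qquad P\le\tfrac{11}{12}-0.244y^2 .$$
Thus $\psi-0.95P\ge0.104-0.286y+0.231y^2>0$ there, and so $\psi\ge0.95P$ everywhere. Convolution with $K$ multiplies the Legendre polynomials of degrees $1,2,3$ by $\frac{29}{30},\frac{113}{125},\frac{1147}{1400}$. Hence, for $t\ge0.28$,
$$K*P-H-k_0\ge-0.00051-0.002t+0.0157t^2+0.079t^3>0.\qquad∎$$

### 4.3. A bound that is exact at the octahedron

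**Lemma 7.** Suppose that all $t_{ij}\le0.42$, and that $|p_j-o_j|\le0.282$ for the vertices $o_j$ of a regular octahedron. Then
$$L(p)-L_0\ge0.077\,\mathcal E-0.0051\sum_j|p_j-o_j|^2 .$$

*Proof.* We move the six peaks of the optimal measure $\mu_o$.

*The test measure.* Near $o_j$, use the coordinate $z$ of (4.1) with $o_j=0$ and $\vartheta=\frac12$. Then $\omega^2=Z/c$, where
$$Z=z\bigg(\frac{{}_2F_1(\frac14,\frac38;\frac98;z^4)}{{}_2F_1(\frac18,\frac14;\frac78;z^4)}\bigg)^2,\qquad c=C^{-2}=3.12536\ldots .$$
The two series have decreasing positive coefficients, beginning $1,\frac1{12},0.033\ldots$ and $1,\frac1{28},0.013\ldots$. So for $|z|\le0.46$,
$$|\log(Z/z)-\tfrac2{21}z^4|\le|z|^8,\qquad|\log Z'-\tfrac{10}{21}z^4|\le|z|^8.\tag{4.2}$$
In particular $z\mapsto Z$ is univalent there and moves points by less than $0.25^\circ$.

Let $\tilde\sigma$ be the round probability measure in the coordinate $Z$. On $D_j=\{|Z|<0.445\}$,
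$$\mu_o=\rho(|Z|)\,\tilde\sigma,\qquad\rho(R)=\frac{(1+R^2)^2}{2cR(1-R/c)^2},$$
and $\rho$ is decreasing. Put $r=0.28$ and $\rho_0=\rho(r)=0.80167\ldots$. Let $k_j^0=(\rho-\rho_0)\tilde\sigma$ on $|Z|\le r$. Its mass is
$$m=\frac r{c-r}-\frac{\rho_0r^2}{1+r^2}=0.04012\ldots .$$
Let $k_j$ be the copy of $k_j^0$ centred at $p_j$, obtained by rotating the $Z$-sphere. Put
$$\nu=\mu_o-\sum k_j^0,\qquad\mu=\nu+\sum k_j .$$

The caps have angular radius less than $31.3^\circ$, and the displacements are less than $16.3^\circ$. So $k_j$ is supported in $D_j$, within $32^\circ$ of $p_j$. The $p_j$ are more than $65^\circ$ apart. Hence the six sets $\operatorname{supp}k_j\cup\operatorname{supp}k_j^0$ are disjoint.

*The change in $F^\flat$.* Take a stereographic coordinate $\zeta$ with $\infty$ at a face centre. Put
$$\lambda=\log(1+|z|^2),\quad\tilde\lambda=\log(1+|Z|^2),\quad\phi=\log\frac{d\tilde\sigma}{dA_\zeta},\quad[\Phi]=\sum_j\big(\Phi(p_j)-\Phi(o_j)\big).$$
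If on each $D_j$ the function $\Phi$ is harmonic plus a multiple of $\tilde\lambda$, the mean value property gives $\sum_j\int\Phi\,d(k_j-k_j^0)=m[\Phi]$. This applies to $\phi$.

It also applies to $V_\nu+\Psi$, where $\Psi$ is the radial logarithmic potential of $(\rho_0-\rho)_+\tilde\sigma$ that vanishes for $|Z|\le r$. Since $\rho$ decreases,
$$0\le\Psi\le(\rho_0-\rho)_+\cdot\log\tfrac{0.445}r\cdot\tilde\sigma(r<|Z|<0.445)\le0.05(\rho_0-\rho)_+ .$$

Let $d$ be the change in $\sum_{i<j}\log|\zeta_i-\zeta_j|$ from $o$ to $p$. From $(o,\mu_o)$ to $(p,\mu)$, the three terms of $F^\flat$ change as follows:
$$\begin{aligned}
\textstyle\int\log\frac{d\mu}{dA}\,d\mu:&\quad\text{by at most }\ m[\phi]-\tfrac12\textstyle\sum_j\int(\rho_0-\rho)_+\,dk_j,\\
\textstyle\int\log|f|\,d\mu:&\quad\text{by }\ [V_\nu]+2md-\tfrac m2[\phi],\\
-\textstyle\int V_\mu\,d\mu:&\quad\text{by }\ -2m[V_\nu]-2m^2d+\tfrac{m^2}2[\phi]+2\textstyle\sum_j\int\Psi\,dk_j .
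\end{aligned}$$

For the first line, note that entropy relative to $\tilde\sigma$ would be unchanged if $\nu$ had constant density $\rho_0$. Where $\rho<\rho_0$, adding a density $k$ costs less, by
$$\int_0^k\log\frac{\rho_0+s}{\rho+s}\,ds\ge\frac{k(\rho_0-\rho)}{\rho_0+k}.$$
On that set $\rho_0+k\le\rho(0.13)<2$.

For the self-interactions in the other two lines, let $W$ be the rotated $Z$-coordinate centred at $p_j$. The function $\log|(\zeta-\zeta')/(W-W')|$ is harmonic in each variable, and equals $-\frac12\phi(p_j)+\text{const}$ at $W=W'=0$. The cross terms follow from the mean value property.

The two remaining integrals against $k_j$ have nonpositive sum. So $F^\flat$ changes by at most
$$2m(1-m)d+\tfrac{m+m^2}2[\phi]+(1-2m)[V_\nu].$$

*Elimination of $V_\nu$.* Liouville's equation says that $\log(d\mu_o/dA)+\log|f_o|-2V_{\mu_o}$ is constant. It follows that $2V_\nu-\phi-(1-2m)\log|f_o/Z|$ is radial on $|Z|<r$. Its Laplacian identifies it as $(\rho_0+2)\tilde\lambda+\text{const}$.

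Substitute this and return to the sphere using (2.1). All terms $\log(1+|\zeta|^2)$ cancel, and we get
$$F_p(\mu)-F_o(\mu_o)\le-2m(1-m)\mathcal E+[\Lambda],$$
$$\Lambda=(1-m+m^2)(\log|Z'|+\lambda-\tilde\lambda)+\tfrac{(1-2m)^2}2\Big(\log\Big|\frac{z(1-z^4)}Z\Big|-3\lambda\Big)+\tfrac{(1-2m)(\rho_0+2)}2\tilde\lambda .$$

We have $\Lambda(o_j)=0$ and $|z(p_j)|\le0.1425$. By (4.2), the coefficient of $\operatorname{Re}z^4$ in $\Lambda$ is $\frac{10}{21}(1-m+m^2)-\frac{23}{42}(1-2m)^2$, of modulus less than $0.006$. Also $|\tilde\lambda-\lambda|\le0.2|z|^6$. Hence at $p_j$,
$$\Lambda\le\tfrac12(1-2m)(\rho_0+6m-1)\lambda+0.01|z|^4\le0.0199|z|^2\le0.0051|p_j-o_j|^2 .$$
Finally, $2m(1-m)>0.077$ and $\mathcal E\ge0$. ∎

## 5. The theta term away from the octahedron

For a probability vector $\alpha$ on $\mathbb G$, write $\mathrm{KL}(\alpha)$ for its entropy relative to the uniform distribution.

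**Lemma 8.** Let $\Pi$ be the law of a pair $(T,T')$ of partitions with both marginals equal to $w$. Let $\alpha$ be the law of $T+T'\in\mathbb G$. Then
$$\log\mathcal M(x)\ge\sum w\log x+\operatorname{Ent}(w)-\tfrac12\mathrm{KL}(\Pi|w\otimes w)-\tfrac12\sum_{k\ge0}\mathrm{KL}(\alpha^{*2^k}).$$

*Proof.* Apply Gibbs' inequality to the sum defining $(x'_v)^2$, using $\Pi$ conditioned on $T+T'=v$. Averaging with weights $\alpha_v$ gives
$$\sum\alpha\log x'+\operatorname{Ent}(\alpha)\ge\sum w\log x+\operatorname{Ent}(w)-\tfrac12\mathrm{KL}(\Pi|w\otimes w)-\tfrac12\mathrm{KL}(\alpha).$$
Repeat with independent pairs at all later steps. After $n$ steps the left side is at most $\log\sum x^{(n)}$. ∎

**Proposition 9.** If $1.4S_2+S_3\ge0.32$, then $\mathcal A+0.095\,\mathcal H>14.0881$.

*Proof.* In Lemma 8 take
$$w_T=\tfrac1{10}-\kappa y_T=\tfrac1{10}(1+z_T),\qquad\Pi=(1+\varepsilon)\,w\otimes w-\varepsilon\operatorname{diag}(w).$$
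We use two sets of parameters.

- **Case I**, $S_2\ge2$: take $\kappa=\frac1{72}$, $\varepsilon=0$, $c_4=\frac13$. Here $z_T\ge-1$.
- **Case II**, $S_2\le2$: take $\kappa=\frac1{64}$, $\varepsilon=\frac1{40}$, $c_4=\frac2{15}$. Here $s_T\le3+\sqrt6$, so $z_T\ge-0.571$.

In both cases $\Pi\ge0$, and $h(z)\le z^2/2-z^3/6+c_4z^4$ on the stated range of $z$. By (3.5), $\sum_{T\supset ij}w_T=\frac25+4\kappa(M_{ij}-\frac65)$. Lemma 8 therefore gives
$$\mathcal A+0.095\mathcal H-14.0881\ge R_1+R_2+R_3,$$
where
$$\begin{aligned}
R_1&=6\log10-14.0881+(0.2-14.4\kappa)E+6\kappa\textstyle\sum M\log M+0.095\mathcal H,\\
R_2&=-30\kappa^2\textstyle\sum y^2-100\kappa^3\sum y^3-6000c_4\kappa^4\sum y^4,\\
R_3&=-3\,\mathrm{KL}(\Pi|w\otimes w)-3\textstyle\sum_k\mathrm{KL}(\alpha^{*2^k}).
\end{aligned}$$
We bound $R_1$ by (3.3) and (3.4), and $R_2$ by Lemma 4 and (3.1). It remains to bound $R_3$.

*The coupling term.* It vanishes in Case I. In Case II we have $\sum z_T=0$ and $\sum z_T^2\le0.43$. On the range of $z_T$,
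$$(1+z)^{-1}\le1-z+2.34z^2,\qquad(1+z)^{-2}\le1-2z+10.1z^2 .$$
So $\sum w^{-1}\le110.1$ and $\sum w^{-2}\le1435$. The ratio $\Pi/(w\otimes w)-1$ equals $\varepsilon$ off the diagonal, and equals $-\varepsilon(1-w_T)/w_T\ge-0.571$ on it. Hence
$$\mathrm{KL}(\Pi|w\otimes w)\le\tfrac92\varepsilon^2+\tfrac16\varepsilon^3\Big(\sum w^{-1}-27\Big)+\tfrac2{15}\varepsilon^4\sum w^{-2}\le0.003105 .$$

*The convolution terms.* The characters of $\mathbb G$ are $v\mapsto(-1)^{|u\cap v|}$. The Fourier coefficient of $\alpha$ at the edge $ij$ is $P(t_{ij})$, where
$$P(t)=(1+\varepsilon)\big(\tfrac15+8\kappa(t+\tfrac15)\big)^2-\varepsilon .$$
On $[-1,1]$ this polynomial is increasing, and $|P|\le\frac19$. Let $P_2$ be its leading coefficient. Put $\varphi=16\alpha-1$ and $\varphi_*=12P(0)+3P(-1)>0$. Fourier inversion gives $\varphi_0=\varphi_*+P_2S_2$ and
$$\varphi_{ij}=4P(t_{ij})-\varphi_*/3+P_2\big(S_2-2(d_i-1)-2(d_j-1)\big).$$
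Here $d_i$ is as in Lemma 4, so $d_i-1\le\max e_k\le\sqrt{4S_2/3}$. The last bracket is therefore at least $-16/3$ in Case I and at least $-4.54$ in Case II. In both cases $\varphi\ge-0.227$, and so $h(\varphi)\le0.543\varphi^2$.

Now $\mathrm{KL}(\alpha)=\frac1{16}\sum h(\varphi_v)$, and $\frac1{16}\sum\varphi_v^2=\sum P(t_{ij})^2$ by Parseval. The function $0.543\varphi^2-h(\varphi)$ increases for $\varphi\ge0$, and $\varphi_0\ge\varphi_*$. Also $\mathrm{KL}(\alpha^{*n})\le\sum P(t_{ij})^{2n}$, so the terms with $k\ge1$ add at most $\frac1{80}\sum P(t_{ij})^2$. Altogether,
$$\sum_k\mathrm{KL}(\alpha^{*2^k})\le0.556\sum_{i<j}P(t_{ij})^2-\frac{0.543\varphi_*^2-h(\varphi_*)}{16}.$$
We evaluate the right side by (3.2).

*Summation.* The resulting lower bounds have the following coefficients, in units of $10^{-6}$.

| Case | Term | $1$ | $S_2$ | $S_3$ | $Q$ | $S_2^{3/2}$ | $S_2^2$ |
|---|---|---:|---:|---:|---:|---:|---:|
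| I | $R_1$ | 73984 | 58787 | 12021 | 868 | 0 | 0 |
| I | $R_2$ | −57385 | −30174 | 1428 | 595 | −2888 | −745 |
| I | $R_3$ | −40377 | −5848 | −1526 | −255 | 0 | 0 |
| II | $R_1$ | 91312 | 68896 | 14269 | 976 | 0 | 0 |
| II | $R_2$ | −72291 | −36820 | 2593 | 381 | −2820 | −477 |
| II | $R_3$ | −23659 | −6554 | −2225 | −428 | 0 | 0 |

In Case I the sum is at least
$$-0.0238+0.0227S_2-0.0029S_2^{3/2}-0.00075S_2^2 .$$
This is concave in $S_2$, and exceeds $0.01$ at $S_2=2$ and at $S_2=12$.

In Case II, using $S_2\le2$, the sum is at least
$$-0.00464+0.0146\,(1.4S_2+S_3)>0.\qquad∎$$

## 6. The theta term near the octahedron

Throughout this section we assume $1.4S_2+S_3<0.32$.

### 6.1. The shape of the configuration

Put
$$W=S_2+S_3=\sum_{i<j}t_{ij}^2(1+t_{ij})<0.32 .$$
Call an edge *long* if $t_{ij}\le-0.68$. There are at least three long edges. Otherwise the remaining edges would have $\sum t^2\ge1$, forcing $W\ge0.32$.

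No two long edges share a vertex. If they did, the other three values of $t$ at that vertex would have a sum $s>0$. Convexity of $t_+^2+t_+^3$ would then give
$$W\ge0.68^2(1-s)+s^2/3+s^3/9>0.327 .$$
So the long edges form a perfect matching.

Label the points $p_{\pm k}=v_k\pm u_k$ for $k=1,2,3$, with $p_k$ matched to $p_{-k}$. Then $u_k\perp v_k$ and $\sum v_k=0$. Put
$$a_k=1+p_k\cdot p_{-k}=2|v_k|^2,\qquad a=\sum a_k .$$
The relation $\sum v_k=0$ gives
$$|v_k|^2\le a/3,\qquad|v_k\cdot v_l|\le a/4\ \ (k\ne l),\qquad\sum a_k^2\le a^2/2 .$$
Let $q$ and $C$ be the sums of $t^2$ and of $t^3$ over the twelve unmatched edges. On these edges
$$t=v_k\cdot v_l+\epsilon\epsilon'\,u_k\cdot u_l+\epsilon\,u_k\cdot v_l+\epsilon'\,u_l\cdot v_k,\qquad\epsilon,\epsilon'=\pm1.\tag{6.1}$$
The number $b_k=|u_k\cdot v_l|$ does not depend on $l\ne k$. Put
$$q_1=4\sum_{k<l}(u_k\cdot u_l)^2,\qquad q_2=8\sum b_k^2 .$$

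**Lemma 10.** We have $a\le0.145$ and $q_1+q_2\le q\le0.28$. Moreover,
$$C\ge-\tfrac{\sqrt3}2\sqrt{q_1}\,q_2-\tfrac34aq,\qquad a\le(0.527+0.473\sqrt{q_1})\,q_2.\tag{6.2}$$
The hypotheses of Lemma 7 hold for a regular octahedron with
$$\sum_j|p_j-o_j|^2\le a+0.16\sum a_k^2+0.31q_1.\tag{6.3}$$

*Proof.* Squaring (6.1) and summing gives $q\ge q_1+q_2$. For cubes, use
$$\tfrac14\sum_{\epsilon,\epsilon'}(n+\epsilon\epsilon'd+\epsilon b+\epsilon'b')^3=n^3+3n(d^2+b^2+b'^2)+6dbb',$$
together with $n\ge-a/4$, Cauchy–Schwarz and $\sum_{k<l}b_k^2b_l^2\le\frac13(\sum b_k^2)^2$. This gives the first part of (6.2). In particular $C\ge-\frac13q^{3/2}-\frac34aq$.

We have
$$S_2=q-2a+\sum a_k^2\ge0,\qquad W=\sum a_k(1-a_k)^2+q+C .$$
The definition of long edges gives $q\ge1.68a$ and $W\ge0.68^2a+0.32q$. So $a<0.32$ and $q<1$. By Jensen's inequality, $\sum a_k(1-a_k)^2\ge a(1-a/2)^2$. Hence
$$0.32>W+0.4S_2\ge G(a,q):=a(1-\tfrac a2)^2+q\big(1-\tfrac13\sqrt q-\tfrac34a\big)+0.4(q-2a)_+ .$$
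On this range $G$ increases with $q$, and $q\ge2a-a^2/2$. The function $G(a,2a-a^2/2)$ increases with $a$ and exceeds $0.324$ at $a=0.145$. So $a\le0.145$.

The function $G(a,0.28)$ is concave on $[0,0.14]$, exceeds $0.322$ at both endpoints, and increases on $[0.14,0.145]$. So $q\le0.28$. By (6.1), the unmatched edges satisfy $|t|\le a/4+\sqrt{q/2}<0.42$.

Let $S$ be the Gram matrix of the $u_k$, and let $\lambda_{\min}$ be its least eigenvalue. Then
$$\lambda_{\min}\ge0.95-\sqrt{q_1/3}\ge0.644 .$$
From $\sum_k(u_k\cdot v_l)^2\ge\lambda_{\min}|v_l|^2$ we get $|v_l|^2\le q_2/(8\lambda_{\min})$ and $a\le q_2/(2\lambda_{\min})$. Convexity in $\sqrt{q_1}\in[0,0.53]$ now gives the second part of (6.2).

Take the polar decomposition $(u_1,u_2,u_3)=O\sqrt S$, and let $o_{\pm k}$ be $\pm$ the $k$-th column of $O$. Since $\sqrt S-I=(\sqrt S+I)^{-1}(S-I)$, the length $|u_k-o_k|$ is at most $1/1.8$ times that of the $k$-th column of $S-I$. Summing squares gives (6.3). For a single point,
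$$|p_{\pm k}-o_{\pm k}|\le0.441\sqrt{q_2}+\frac{\sqrt{q_1+0.0094}}{3.6}<0.282,$$
by Cauchy–Schwarz. ∎

### 6.2. The local inequality

Put $\delta=\log M-\log M^0$ and $\tau=M-M^0$, as functions on edges. Then $\|\tau\|^2=q+\sum a_k^2\le0.291$.

**Lemma 11.** There is a constant $\kappa\in[0.0155,0.01575]$ such that
$$\mathcal A-\mathcal A_0\ge6\kappa\sum M\delta+(14.4\kappa-0.2)\mathcal E-0.0407\|\tau\|^2-0.0102q_1 .$$

*Proof.* *Step 1: a tangent plane.* The function $\log\sum x^{(n)}$ is convex in the variables $\log x'_v$, because sums, products and positive powers preserve log-convexity. Its gradient at the octahedron is a probability vector invariant under the octahedral group. A subsequential limit $\alpha$ of these gradients satisfies
$$\log\frac{\mathcal M(x)}{\mathcal M(x^0)}\ge\sum_v\alpha_v\log\frac{x'_v}{(x^0)'_v}.\tag{6.4}$$

To estimate $\alpha$, let $m_k$ be the mean of $x^{(k)}$ over its 16 entries. For $k\ge1$ we have $\max x^{(k+1)}=x_0^{(k+1)}=m_{k-1}$. Hence
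$$\sum_v\frac{\partial x_v^{(k+1)}}{\partial x_u^{(k)}}=\sum_v\frac{x_{u+v}^{(k)}}{16\,x_v^{(k+1)}}\ge\frac{m_k}{m_{k-1}} .$$
These bounds telescope in the chain rule and give $\alpha_v\ge(x^0)'_v/\sum x^0$.

Let $\alpha_0,\alpha_1,\alpha_2$ be the values of $\alpha$ at $0$, on matched edges and on unmatched edges. Then
$$\alpha_0\ge0.08009,\quad\alpha_1\ge0.05663,\quad\alpha_2\ge0.06222,\quad\alpha_0+3\alpha_1+12\alpha_2=1.\tag{6.5}$$

Let $\mathbb E_v$ denote expectation over ordered pairs $(T,T')$ with $T+T'=v$, weighted in proportion to $x^0_Tx^0_{T'}$. Put $\eta=\log x-\log x^0=\mathcal I\delta/4$. The right side of (6.4) is
$$\tfrac12\sum_v\alpha_v\log\mathbb E_v\,e^{\eta_T+\eta_{T'}} .$$
Call the four partitions into opposite faces simply *faces*. With $\beta=1-1/\sqrt2$, the laws are as follows.

- For $v=0$, each face has probability $\frac1{16}$, and each other partition has probability $\frac18$.
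- For matched $v$, there are three unordered pairs, with probabilities $\frac14,\frac14,\frac12$. The first two consist of faces.
- For unmatched $v$, the probabilities are $\beta,\beta,1-2\beta$. The first two pairs each contain one face.

The resulting marginal law $w^0$ of $T$ gives the faces total mass $\frac14\alpha_0+\frac32\alpha_1+12\beta\alpha_2$. Define $\kappa$ by equating this mass with $0.4-4.8\kappa$. Then $w^0=\frac1{10}+\kappa\,\mathcal I(M^0-\frac65)$, and (6.5) gives the stated range for $\kappa$.

*Step 2: the covariance form.* Define
$$\mathcal Q(\eta,\xi)=\tfrac12\sum_v\alpha_v\operatorname{Cov}_v(\eta_T+\eta_{T'},\,\xi_T+\xi_{T'}).$$
Under the octahedral group of order 48, the zero-sum vectors in $\mathbb R^{10}$ split into four inequivalent irreducible representations. On each of them, $\mathcal Q(\xi,\xi)=\theta|\xi|^2/10$ for a constant $\theta$.

Label the faces by signs $\pm(\epsilon_1,\epsilon_2,\epsilon_3)$. Let $T_k^\pm$ be the two partitions that split only the $k$-th matched pair. With $\beta'=2\beta(1-2\beta)$, evaluation on one vector in each representation gives:

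| Dimension | Vector | $\theta$ | Lower bound |
|---|---|---|---|
| 1 | $\mathbf 1_{\text{faces}}-\frac25$ | $\frac{25}{12}(\frac34\alpha_0+3\alpha_1+12\beta'\alpha_2)$ | 0.85 |
| 2 | $1$ on $T_1^\pm$, $-1$ on $T_2^\pm$ | $\frac54(2\alpha_0+2\alpha_1+32\beta'\alpha_2)$ | 0.85 |
| 3 | $\pm1$ on $T_3^\pm$ | $\frac52(\alpha_0+8(\beta+\beta')\alpha_2)$ | 0.85 |
| 3 | $\epsilon_1\epsilon_2$ on faces | $\frac54(\alpha_0+2\alpha_1+(16\beta+4\beta')\alpha_2)$ | 0.68 |

By (6.5), the $\alpha_0$ term is at most a quarter of the total in every row. By (6.1), the component of $\tau$ that $\mathcal I$ maps to the last representation has squared norm $q_1$.

Let $\xi$ be the zero-sum vector with $\mathcal Q(\cdot,\xi)=\kappa\langle\cdot,\mathcal I\tau\rangle$. By (3.5),
$$|\xi|\le\frac{20\kappa\|\tau\|}{0.68}\le\frac14,\qquad\mathcal Q(\xi,\xi)\le40\kappa^2\Big(\frac{\|\tau\|^2-q_1}{0.85}+\frac{q_1}{0.68}\Big).\tag{6.6}$$

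*Step 3: Gibbs' inequality.* Under $\mathbb E_v$, put $Y=\eta_T+\eta_{T'}$, and let $Y_1$ be $\xi_T+\xi_{T'}$ minus its mean. Cauchy–Schwarz gives $|Y_1|\le2|\xi|\le\frac12$ for $v=0$, and $|Y_1|\le\sqrt{7/4}\,|\xi|<\frac13$ for $v\ne0$. So $h(Y_1)\le0.614Y_1^2$ and $h(Y_1)\le0.568Y_1^2$, respectively.

Gibbs' inequality with density $1+Y_1$ reads
$$\log\mathbb E_ve^Y\ge\mathbb E_vY+\operatorname{Cov}_v(Y,Y_1)-\mathbb E_vh(Y_1).$$
Summing over $v$ with weights $\alpha_v/2$, we obtain
$$\log\frac{\mathcal M(x)}{\mathcal M(x^0)}\ge\big\langle\tfrac1{10}+\kappa\,\mathcal I(M-\tfrac65),\,\eta\big\rangle-0.58\,\mathcal Q(\xi,\xi).$$
By (3.5), six times the inner product equals $\sum(0.6-7.2\kappa+6\kappa M)\delta$. The lemma now follows from (6.6) and $\sum\delta=-2\mathcal E$. ∎

**Proposition 12.** If $1.4S_2+S_3<0.32$ and $p$ is not a regular octahedron, then, with $o_j$ as in Lemma 10,
$$\mathcal R:=\mathcal A-\mathcal A_0+0.077\,\mathcal E-0.0051\sum_j|p_j-o_j|^2>0 .$$

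*Proof.* The unmatched values of $t$ sum to $-a$. Taylor's formula therefore gives
$$\sum M\delta\ge\frac q2+\frac C6+\frac14\sum a_k^2,\qquad2\mathcal E\ge\frac q2+\frac C3-\frac a2+\frac18\sum a_k^2 .$$
Both left sides are nonnegative, the first because $\sum M=\sum M^0$. In the bound for $\mathcal R$ given by Lemma 11, their coefficients are at least $0.093$ and $0.05$. Using (6.3) and $\sum a_k^2\le0.0725a$, we get
$$\mathcal R\ge0.0308q+\tfrac{0.193}6\,C-0.031a-0.0118q_1 .$$
Now apply (6.2), together with $a\le0.145$ and $q\ge q_1+q_2$:
$$\mathcal R\ge0.0155q_1+0.0109q_2-0.043\sqrt{q_1}\,q_2 .$$
Since $q_2\le0.28$, the last term is at least $-0.023\sqrt{q_1q_2}$. Since $2\sqrt{0.0155\cdot0.0109}>0.025$, we have $\mathcal R>0$ unless $q_1=q_2=0$. In that case $a=0$ by (6.2), and $p$ is a regular octahedron by (6.3). ∎

## 7. Proofs of the theorems

Let $p$ be a balanced configuration that is not a regular octahedron.

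If $1.4S_2+S_3\ge0.32$, then Proposition 9, Lemmas 5 and 6, and (3.6) give
$$\mathcal A+L>14.0881+0.12021=14.0877+0.12061\ge\mathcal A_0+L_0 .$$
Otherwise, Lemmas 7 and 10 and Proposition 12 give
$$\mathcal A+L-\mathcal A_0-L_0\ge\mathcal R>0 .$$
By Proposition 3, $B$ is the unique maximizer of $\det\Delta$ among hyperbolic surfaces of genus two. By [OPS], the hyperbolic metric is the unique maximizer of area $4\pi$ in its conformal class. This proves Theorem 1. ∎

In both cases we have also shown $\mathcal A-\mathcal A_0+0.095\,\mathcal E>0$, since $\mathcal E\ge\mathcal H\ge0$. By Proposition 3,
$$6\log\frac{\mathcal F(B)}{\mathcal F(X)}=5(\mathcal A-\mathcal A_0)+\mathcal E>0.525\,\mathcal E\ge0 .$$
The points of the Siegel half-space that are not period matrices of curves correspond to products of elliptic curves, and $\mathcal F$ vanishes there. This proves Theorem 2. ∎

**A consistency check, not used in the proofs.** The absolutely normalized flat formula of [K2, Theorem 1.1] and the singular anomaly formula of [K3] identify the constant in Proposition 3 as
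$$12\zeta_R'(-1)-3+6\log\pi+\tfrac{49}2\log2=18.86543\ldots .$$
With $\mathcal A_0\approx14.08769$ and $L_0\approx0.1206$, this gives $\det\Delta_B\approx4.7227$, in agreement with the independent computation in [SU].
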